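# Generic unbounded Sobolev orbits for the cubic Schrödinger equation in a harmonic trap

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the unforced defocusing equation $i\partial_tu=(-\Delta+|x|^2)u+|u|^2u$ on $\mathbb R^2$ and $\mathbb R^3$. For every $s>1$ we prove that Baire-generic data in the harmonic Sobolev space of order $s$ give solutions that are unbounded in $H^s$, with an explicit rate along a sequence of times. We also prove generic unbounded growth for the continuous resonant equation, which answers a question of Hani and Thomann.

## 1. Introduction

We study the Gross–Pitaevskii equation
$$i\partial_tu=Hu+|u|^2u,\qquad H=-\Delta+|x|^2,\qquad x\in\mathbb R^d,\quad d\in\{2,3\}.\tag{GP}$$
Let $\Sigma^s$ be the space with norm $\|H^{s/2}f\|_{L^2}\simeq\|f\|_{H^s}+\|\langle x\rangle^sf\|_{L^2}$. For $s\ge1$ the equation is globally well posed in $\Sigma^s$, and the energy bounds the $\Sigma^1$ norm. Can a higher norm be unbounded along a solution? This is the analogue for the trap of Bourgain's question on the torus [2].

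For $d=2$, the resonant system of (GP) is, up to a rescaling of time, the continuous resonant equation of Faou, Germain and Hani [9, 12]:
$$i\partial_\tau w=\mathcal T(w),\qquad \mathcal T(w)=\int_{\mathbb R}e^{-it\Delta}\big(|e^{it\Delta}w|^2e^{it\Delta}w\big)\,dt.\tag{CR}$$
We use the same formula for $d=3$.

### Previous results

For (GP), Planchon, Tzvetkov and Visciglia [19] proved $\|u(t)\|_{\Sigma^s}\lesssim \langle t\rangle^{2(s-1)/3+\varepsilon}$ for $d=2$ and even integers $s$. Song, Zhang and Zheng [21] extended this to all $s>1$, and obtained the exponent $s-1+\varepsilon$ for $d=3$.

Growth was known for modified equations. Faou and Raphaël [10] obtained it for the linear oscillator with a decaying time-dependent potential. Chabert [4] obtained it for (GP) with such a potential added, and stated the unforced problem as open. Schwinte and Thomann [20] and Thomann [23] obtained it for two Lowest Landau Level equations coupled with opposite signs.

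Hani and Thomann [16] asked whether Sobolev norms can grow for (CR). They noted that this would give large finite growth for (GP). To our knowledge, both questions have remained open.

On $\mathbb T^2$, large finite growth is due to Colliander, Keel, Staffilani, Takaoka and Tao [7], with time bounds by Guardia and Kaloshin [13]. Unbounded orbits on $\mathbb R\times\mathbb T^2$ were found in [15]. Very recently, Chen [5] constructed particular solutions on $\mathbb T^2$ whose $H^s$ norm tends to infinity. That construction uses the integrable one-dimensional equation contained in the torus problem, which has no counterpart in (GP).

### New results

**Theorem 1.** *Let $d\in\{2,3\}$ and $s>1$. There is a dense $G_\delta$ set of data in $\Sigma^s(\mathbb R^d)$ whose solutions of (GP) satisfy, in both time directions,*
$$\limsup_{t\to\pm\infty}\frac{\|u(t)\|_{H^s}}{(\log|t|)^\alpha}=\infty\quad\text{for all }\alpha<\frac{s-1}{2s+1}\qquad(d=2),$$
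$$\limsup_{t\to\pm\infty}\frac{\|u(t)\|_{H^s}}{(\log\log|t|)^\alpha}=\infty\quad\text{for all }\alpha<\frac{s-1}{9}\qquad(d=3).$$

Thus unbounded orbits start arbitrarily close to every datum, including zero and the ground states. Such growth is impossible at $s=1$.

**Theorem 2.** *Let $d=2$ and $s>1$, and consider (CR).*

*(a) For a dense $G_\delta$ set of data in $\Sigma^s$, $\limsup_{\tau\to\infty}(\log\tau)^{-\alpha}\|w(\tau)\|_{\Sigma^s}=\infty$ for all $\alpha<\frac{s-1}{2s+1}$.*

*(b) For a dense $G_\delta$ set of data in $H^s$, $\limsup_{\tau\to\infty}\tau^{-\alpha}\|w(\tau)\|_{H^s}=\infty$ for all $\alpha<\frac{s-1}{3}$.*

These theorems give growth along sequences of times. We do not prove that the norm tends to infinity, which is the stronger form of the problem stated in [4]. We also do not obtain Schwartz data, and we do not claim that the rates are optimal.

### Method

The starting point is the superposition principle behind Thomann's multi-solitons [23]: solutions moved far apart by magnetic translations almost do not interact. Magnetic translations are the phase-space translations onto circular orbits of the trap. We place a small profile on orbits of large angular momentum, which never come near the bulk of the solution. There are three steps.

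1. We construct solutions of (CR) whose $H^s$ norm grows by an arbitrarily large factor (Sections 3 and 4).
2. We concentrate such a solution, translate it far away, and add it to a given datum. In [23] the other components are explicit solitons, whereas here the bulk is unknown. We show that a bound on the $\Sigma^s$ norm of the full solution already forces the added profile to follow (CR) in a weak norm. The profile then violates that bound (Section 5).
3. Baire's theorem concludes (Section 6).

The use of Baire's theorem follows Hani [14] and Gérard and Grellier [11]. The $SL_2(\mathbb R)$ symmetry used in Section 3 is that of Pitaevskii and Rosch [18], also exploited in [10]. Lemma 2.2 is in the spirit of the well-posedness in the weak topology of Killip, Visan and Zhang [17].

## 2. Preliminaries

Throughout, $s>1$ is fixed, $\|\cdot\|$ is the $L^2$ norm, and $(f,g)=\int f\bar g$. We write
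$$D=-i\nabla,\qquad I=[-\pi/4,\pi/4],\qquad \nu=(d-2)/4.$$

### 2.1 Standard facts

For $a\ge0$ and $1<p<\infty$ one has $\|H^{a/2}f\|_{L^p}\simeq\|\langle D\rangle^af\|_{L^p}+\|\langle x\rangle^af\|_{L^p}$ [8]. For $|t|<\pi/4$ the lens formula reads
$$e^{-itH}f(x)=(\cos2t)^{-d/2}e^{-\frac i2|x|^2\tan2t}\big(e^{\frac i2(\tan2t)\Delta}f\big)\Big(\frac{x}{\cos2t}\Big).\tag{2.1}$$
Up to constant phases, $e^{-i\pi H/4}$ is the unitary Fourier transform and $e^{-i\pi H/2}$ is the reflection $x\mapsto-x$.

The dispersive bound $|t|^{-d/4}$ from $L^{4/3}$ to $L^4$ and the Strichartz estimates hold for $e^{it\Delta}$ on $\mathbb R$ and for $e^{-itH}$ on $I$. With Sobolev embedding they give
$$\|H^{a/2}e^{-itH}f\|_{L^4(I\times\mathbb R^d)}\lesssim\|f\|_{\Sigma^{a+\nu}},\tag{2.2}$$
$$\|e^{it\Delta}f\|_{L^{2(d+2)/d}_{t,x}}\lesssim\|f\|,\qquad \|e^{it\Delta}f\|_{L^4_{t,x}}+\|e^{it\Delta}f\|_{L^{d+2}_{t,x}}\lesssim\|f\|_{H^1}.\tag{2.3}$$

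We use the standard energy-subcritical Cauchy theory [3, §9.2]. The flow of (GP) is global and continuous on $\Sigma^1$, and $\Sigma^s$ regularity persists. If $\|u(0)\|_{\Sigma^1}\le E_0$, then $u$, $\nabla u$ and $xu$ have Strichartz norms at most $C(E_0)$ on every interval of length $\pi$.

**Lemma 2.1.** *Let $u\in C(\mathbb R;\Sigma^s)$ solve (GP) with $\|u(0)\|_{\Sigma^1}\le E_0$. For $t_0\in\mathbb R$ and $0<b\le\pi/4$,*
$$\int_{|t-t_0|\le b}\big\||u|^2u\big\|_{\Sigma^s}\,dt\lesssim_{E_0} b^{1/3}\|u(t_0)\|_{\Sigma^s},\tag{2.4}$$
$$\|u(t_0)\|_{\Sigma^s}\lesssim_{E_0}\sup_{t_0\le t\le t_0+\pi/4}\|u(t)\|_{H^s}.\tag{2.5}$$

*Proof.* The pair $(3,r)$ is admissible for $r=6$ if $d=2$ and for $r=18/5$ if $d=3$. On unit balls, $\|u\|_{L^\infty}\lesssim\|u\|_{L^r}^{1-d/r}\|u\|_{W^{1,r}}^{d/r}$, and $1-d/r\ge1/6$. Hence
$$\|\langle x\rangle^{1/6}u\|_{L^3(t_0+I;L^\infty)}\lesssim1.$$
The tame product estimate gives
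$$\big\||u|^2u\big\|_{\Sigma^s}\lesssim\|\langle x\rangle^{1/6}u\|_{L^\infty}^2\big(\|u\|_{H^s}+\|\langle x\rangle^{s-1/3}u\|\big).$$
By Gronwall's inequality, $\|u(t)\|_{\Sigma^s}\lesssim\|u(t_0)\|_{\Sigma^s}$ on $t_0+I$. Hölder's inequality in time then gives (2.4).

By Duhamel's formula,
$$\|\langle x\rangle^su(t_0)\|=\|e^{-i\pi H/4}u(t_0)\|_{H^s}\lesssim\sup_{[t_0,t_0+\pi/4]}\big(\|u\|_{H^s}+\|\langle x\rangle^{s-1/3}u\|\big).$$
The last term is at most $\varepsilon\|u(t_0)\|_{\Sigma^s}+C_\varepsilon\|u\|$. Taking $\varepsilon$ small gives (2.5). ∎

### 2.2 The resonant operator

With $F_j=e^{it\Delta}f_j$, the trilinear form of $\mathcal T$ is given by
$$(\mathcal T(f_1,f_2,f_3),f_4)=\iint F_1\overline{F_2}F_3\overline{F_4}\,dx\,dt.$$
By (2.3), this is bounded by the $H^1$ norms of any two of the $f_j$ times the $L^2$ norms of the other two. By the Leibniz rule, $\mathcal T$ is bounded on $H^1$.

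We use symmetries in the following way. Suppose that (CR) is solved as an ODE in a Hilbert space on which $\mathcal T$ is bounded, and that $\mathcal T$ commutes with a unitary group $e^{iaA}$. The flow is smooth and equivariant, so it preserves the domain of each $A^k$. Differentiating the constant $(\mathcal T(e^{iaA}f),e^{iaA}f)$ gives $\operatorname{Im}(\mathcal T(f),Af)=0$, so $(Aw,w)$ is conserved. This applies to $A=1$, $D_j$ and $\Delta$. In particular $\|w\|_{H^1}$ is conserved. The Hamiltonian $(\mathcal T(w),w)$ is conserved as well.

Now let $d=2$. Then $\mathcal T$ is bounded on $L^2$, so (CR) has a global smooth flow on $L^2$. This flow preserves $H^s$ and $\Sigma^s$ [9, 12]. By (2.1),
$$(\mathcal T(f),g)=\int_I\big(|e^{-itH}f|^2e^{-itH}f,\,e^{-itH}g\big)\,dt.\tag{2.6}$$
The integrand is $\pi/2$-periodic, so $\mathcal T$ commutes with $e^{iaH}$. Hence the flow preserves the Schwartz class and the $\Sigma^1$ norm. The operator $\mathcal T$ also commutes with unitary dilations and with $e^{iax_j}$. The latter gives a Leibniz rule for $x_j$, so $\mathcal T$ is bounded on $\Sigma^1$.

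The next lemma expresses the decoupling of distant profiles.

**Lemma 2.2.** *Let $d\in\{2,3\}$. There is $\sigma\in(0,1/2]$ such that the norm $\|f\|_Z=\|\langle y\rangle^{-\sigma}f\|$ satisfies*
$$\|\mathcal T(f)-\mathcal T(g)\|_Z\lesssim\big(\|f\|_{H^1}^2+\|g\|_{H^1}^2\big)\|f-g\|_Z .$$

*Proof.* Let $f_1,f_2$ have unit $L^2$ norm and Fourier supports in $\{|\xi|\le\varrho\}$ and $\{1/2\le|\xi|\le1\}$ respectively, with $\varrho\le1/8$. We use two known estimates:

- Bourgain's bilinear estimate, $\|F_1F_2\|_{L^2_{t,x}}\lesssim\varrho^{1/2}$ ([1], and [6, Lemma 3.4] for $d=3$);
- Tao's bilinear restriction theorem, $\|F_1F_2\|_{L^p_{t,x}}\lesssim1$ for $p>\frac{d+3}{d+1}$ [22].

Put $q=(d+2)/d$. Then $\|F_1F_2\|_{L^q}\lesssim\varrho^{2\sigma}$ for some $\sigma>0$. For $d=2$ this is the first estimate. For $d=3$, interpolate it with the second at $p=8/5$.

The $L^q$ norm of $F_1F_2$ is invariant under unitary dilations. It is also unchanged if both $f_j$ are replaced by $\hat f_j$, because
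$$|e^{it\Delta}f(x)|=|2t|^{-d/2}\big|(e^{-i\Delta/(4t)}\hat f)(x/2t)\big|.$$
We may therefore apply the bound to functions with separated spatial supports. Let $v_0$ be the restriction of a function $v$ to $\{|y|\le1\}$, and $v_j$ its restriction to $\{2^{j-1}<|y|\le2^j\}$. Then
$$\|e^{it\Delta}v_j\,e^{it\Delta}\phi_k\|_{L^q}\lesssim2^{-2\sigma|j-k|}\|v_j\|\,\|\phi_k\|,$$
where the case $|j-k|\le2$ follows from (2.3). Schur's test gives
$$\|e^{it\Delta}v\,e^{it\Delta}\phi\|_{L^q}\lesssim\|v\|_Z\|\langle y\rangle^\sigma\phi\|.$$

Finally, $(\mathcal T(f)-\mathcal T(g),\phi)$ is a sum of three quadrilinear terms, each containing $v=f-g$ and $\phi$. Estimate the other two factors in $L^{d+2}$ by (2.3). ∎

**Definition.** Let $0<\delta\le1\le K,T,L$. A *$(\delta,K,T,L)$-amplifier* is a solution $w\in C^1([0,T];H^1)$ of (CR), together with a function $\varphi$, such that
$$\|w(0)\|_{H^s}\le\delta,\qquad \sup_{[0,T]}\|w\|_{H^1}\le1,\qquad \|\langle y\rangle^sw(0)\|\le L,$$
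$$\|\varphi\|_{H^{-s}}\le1,\qquad\|\langle y\rangle\varphi\|\le L,\qquad|(w(T),\varphi)|\ge K.$$
In particular $\|w(T)\|_{H^s}\ge K$.

## 3. Amplifiers in dimension two

**Proposition 3.1.** *Let $d=2$, $0<\delta\le1$ and $\theta>3/(s-1)$. For all large $K$ there is a $(\delta,K,T,L)$-amplifier with $T\le K^\theta$ and $L\le K^C$. Moreover $w$ is Schwartz and $\|w\|_{\Sigma^1}\lesssim1$.*

The datum is a Gaussian plus a faint ring at rest at radius $2\sqrt N$. The Gaussian slowly shifts the phase of the ring's oscillation in the trap. After a time of order $N^{3/2}$ the ring has momentum of order $\sqrt N$. To prove this we only need to follow a few quadratic quantities.

### 3.1 The radial equation

The functions $\ell_n=\pi^{-1/2}\mathrm L_n(|x|^2)e^{-|x|^2/2}$, where $\mathrm L_n$ is the Laguerre polynomial, form an orthonormal basis of radial $L^2$. They satisfy $H\ell_n=(4n+2)\ell_n$. Put $\mathcal N=4\mathcal T$. By (2.6), for $z=\sum z_n\ell_n$,
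$$\mathcal N(z)_n=\sum_{k+l=j+n}C_{kljn}z_kz_l\bar z_j,\qquad C_{kljn}=2\int_0^\infty \mathrm L_k\mathrm L_l\mathrm L_j\mathrm L_n\,e^{-2\rho}\,d\rho .$$

Let $p_n=4^{-n}\binom{2n}{n}$, so that $p_n\sim(\pi n)^{-1/2}$. Since $p_{n+1}-p_n=-p_n/(2n+2)$, this sequence is decreasing and convex. We claim that
$$C_{k,l,k+l,0}=p_kp_l.\tag{3.1}$$
Indeed, the generating function $\sum \mathrm L_n(\rho)\xi^n=(1-\xi)^{-1}e^{-\rho\xi/(1-\xi)}$ gives
$$\sum C_{klj0}\,\xi^k\zeta^l\omega^j=\frac{2}{2-\xi-\zeta-\omega+\xi\zeta\omega}.$$
Replace $(\xi,\zeta)$ by $(\xi/\omega,\zeta/\omega)$ and take the constant term in $\omega$. The result is $(1-\xi)^{-1/2}(1-\zeta)^{-1/2}$, which proves (3.1).

Define
$$J_0\ell_n=(n+\tfrac12)\ell_n,\qquad J_+\ell_n=(n+1)\ell_{n+1},\qquad J_-\ell_n=n\ell_{n-1}.$$
Then $[J_0,J_\pm]=\pm J_\pm$ and $[J_-,J_+]=2J_0$. By the Laguerre recurrence, $H=4J_0$ and $-\Delta=2J_0+J_++J_-$ on radial functions.

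The self-adjoint combinations of $J_0,J_\pm$ generate the metaplectic action of $SL_2(\mathbb R)$, which is also generated by $e^{iaH}$, $e^{ia\Delta}$ and dilations. This action is unitary, commutes with $\mathcal N$, and is smooth on Schwartz functions. Group elements near the identity are uniformly bounded on each $\Sigma^k$.

### 3.2 The datum and a moving frame

Fix $0<\gamma<\min(\frac12,\frac{s-1}{2})$. For a large integer $N$ set
$$\eta=N^{-1/2-\gamma},\qquad\kappa=N\eta^2=N^{-2\gamma},\qquad Y_*=p_N\eta^2,\qquad T_0=\pi N/p_N\simeq N^{3/2}.$$
Note that
$$T_0Y_*=\pi\kappa,\qquad \eta^3\simeq N^{-\gamma}Y_*.\tag{3.2}$$
Below, $o(\cdot)$ refers to $N\to\infty$ and is uniform in time.

Take a nonzero $\chi\in C_c^\infty(\mathbb R)$. The components of $N^{-1/4}\chi(|x|-2\sqrt N)$ along $\ell_0$ and $\ell_1$ are $O(e^{-N})$. Remove them and normalize the result to have $L^2$ norm $\eta$. This gives a radial Schwartz function $r^0$ with
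$$\|r^0\|_{H^s}\lesssim\eta,\qquad\|(H-4N)r^0\|\lesssim\eta\sqrt N,\qquad\|\langle x\rangle^sr^0\|\lesssim N^{s/2}.\tag{3.3}$$
Let $w$ solve $i\dot w=\mathcal N(w)$ with $w(0)=\sqrt{1-\eta^2}\,\ell_0+r^0$.

Write $z=V(\tau)w(\tau)$, where $V$ solves the following ODE on the group:
$$\dot V=i(\beta J_++\bar\beta J_-)V,\qquad V(0)=1,\qquad \beta z_0+2\bar\beta z_2=\mathcal N(z)_1 .$$
The last equation determines $\beta$ smoothly as long as $|z_0|>2|z_2|$. We have
$$i\dot z=\mathcal N(z)-(\beta J_++\bar\beta J_-)z,$$
and the choice of $\beta$ gives $z_1\equiv0$. Thus $z=a\ell_0+r$ with $r=\sum_{n\ge2}z_n\ell_n$.

With all summation indices at least $2$, define
$$M=\sum|z_n|^2=1-|a|^2,\qquad Y=\sum p_n|z_n|^2,\qquad E=\sum n|z_n|^2,$$
$$P=\sum(n+1)z_{n+1}\bar z_n,\qquad S=\sum p_nz_{n+1}\bar z_n,\qquad Q=\sum p_kp_lz_kz_l\bar z_{k+l}.$$
Sort the terms by the number of zero indices, and use (3.1) and $p_1=1/2$. This gives
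$$(\mathcal N(z),z)=|a|^4+4|a|^2Y+4\operatorname{Re}(\bar aQ)+(\mathcal N(r),r),\tag{3.4}$$
$$i\dot a=(|a|^2+2Y)a+Q,\qquad \beta a+2\bar\beta z_2=aS+\mathcal N(r)_1,\tag{3.5}$$
$$i\dot z_n=2p_n|a|^2z_n+F_n-\beta nz_{n-1}-\bar\beta(n+1)z_{n+1}\qquad(n\ge2),\tag{3.6}$$
where $F_n=\bar a\,\partial_{\bar z_n}Q+a\,\overline{\partial_{z_n}Q}+\mathcal N(r)_n$.

Also $(J_0z,z)=E+\frac12$ and $(J_-z,z)=P$. By symmetry, $\mathcal N$ does not contribute to their time derivatives. The commutation relations therefore give
$$\dot P=i\beta(1+2E),\qquad\dot E=i(\beta\bar P-\bar\beta P).\tag{3.7}$$

### 3.3 Three almost conserved quantities

**Lemma 3.2.** *The frame exists on $[0,T_0]$, and on this interval*
$$M=\eta^2+o(Y_*),\qquad Y=(1+o(1))Y_*,\qquad E=(1+o(1))\kappa,\qquad \beta=S+o(Y_*)=O(Y_*).$$

*Proof.* By (3.3), $\sum_{n\ge2}(n-N)^2|z_n(0)|^2\lesssim N\eta^2$. Hence $E(0)=(1+o(1))\kappa$. The modes of $r^0$ with $|n-N|\ge N^{0.9}$ carry mass $O(N^{-0.8}\eta^2)=o(Y_*)$, so $Y(0)=(1+o(1))Y_*$.

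By continuity, it suffices to prove the estimates on an initial subinterval of $[0,T_0]$ on which
$$M\le2\eta^2,\qquad Y\le2Y_*,\qquad E\le2\kappa.$$
There $|S|\lesssim Y_*$ and $\|\mathcal N(r)\|\lesssim\eta^3=o(Y_*)$. The claim about $\beta$ follows from (3.5). Since $|P|\lesssim E$, (3.7) and (3.2) give $E=E(0)+O(\kappa^2)$. It remains to treat $M$ and $Y$.

*A trilinear bound.* Let $X=\sum_{n\ge2} n^{-(1-\gamma)/2}|z_n|^2$. By Hölder's inequality,
$$X\lesssim Y^{1-\gamma}M^\gamma\lesssim N^{\gamma/2}Y_*.$$
Suppose that two of the sequences $f^1,f^2,f^3$ equal $r$ and the remaining one is $f\in\ell^2$. Then, for $j\in\{0,\pm1\}$,
$$\sum_{k,l\ge2}p_kp_l\,|f^1_kf^2_lf^3_{k+l+j}|\lesssim X\|f\|.\tag{3.8}$$
To see this, write $|z_n|=n^{(1-\gamma)/4}y_n$ in both copies of $r$, so that $\|y\|^2=X$. The resulting coefficient is
$$\lesssim(kl)^{-1/2}\max(k,l)^{(1-\gamma)/2}\le\min(k,l)^{-(1+\gamma)/2}.$$
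Apply Cauchy–Schwarz first in the larger of $k,l$ and then in the smaller. This proves (3.8). In particular,
$$|Q|\lesssim\eta X=o(Y_*),\qquad \|F\|\lesssim N^{\gamma/2}Y_*.$$

*A normal form.* By (3.5), $\dot M=-2\operatorname{Im}(\bar aQ)$. Set
$$\omega_{kl}=1+2p_{k+l}-2p_k-2p_l\qquad(k,l\ge2).$$
By convexity, $\omega_{kl}$ is nondecreasing in each index, so $\omega_{kl}\ge\omega_{22}=3/64$. Define
$$b_{kl}=\frac{p_kp_l}{\omega_{kl}},\qquad B=\sum_{k,l\ge2}b_{kl}z_kz_l\bar z_{k+l},$$
and put $b_{1l}=b_{k1}=0$. Then $|b_{kl}|\lesssim p_kp_l$ and $|b_{k\pm1,l}-b_{kl}|\lesssim p_kp_l/k$, and symmetrically in $l$. By (3.8), $|B|\lesssim\eta X=o(Y_*)$.

After a shift of indices, the two frame terms in (3.6) contribute to $\dot B$ the quantity
$$i\beta\sum b^+_{kl}z_kz_l\bar z_{k+l+1}+i\bar\beta\sum b^-_{kl}z_kz_l\bar z_{k+l-1},$$
where
$$b^+_{kl}=(k+1)b_{k+1,l}+(l+1)b_{k,l+1}-(k+l+1)b_{kl},$$
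$$b^-_{kl}=kb_{k-1,l}+lb_{k,l-1}-(k+l)b_{kl}.$$
The difference bounds give $|b^\pm_{kl}|\lesssim p_kp_l$, so this contribution is $O(|\beta|\eta X)$. The term $F$ contributes $O(X\|F\|)$. Using (3.5) and (3.6), we obtain
$$\frac d{d\tau}\frac Ba=i\bar aQ+O\big(|B|(Y+|Q|)+X\|F\|+|\beta|\eta X\big)=i\bar aQ+O(N^\gamma Y_*^2).$$
Hence $M-2\operatorname{Re}(B/a)$ varies by at most $O(T_0N^\gamma Y_*^2)=O(N^{-\gamma}Y_*)$. This proves $M=\eta^2+o(Y_*)$.

Finally, the conserved quantity (3.4) equals $1-2M+4Y+o(Y_*)$. Therefore $Y=Y(0)+o(Y_*)$. ∎

### 3.4 Proof of Proposition 3.1

*The ring stays near the mode $N$.* Put
$$q_n=\frac{p_n}{p_N}-1+\frac{n-N}{2N+2}.$$
This sequence is convex and vanishes at $N$ and $N+1$, so $q_n\ge0$. By Lemma 3.2,
$$\sum_{n\ge2} q_n|z_n|^2=\frac Y{p_N}-M+\frac{E-NM}{2N+2}=o(\eta^2).$$
Write $x=n/N$. We have $p_n/p_N\simeq x^{-1/2}$ for $n\ge1$, and $q_n\to x^{-1/2}+x/2-3/2$ locally uniformly in $x>0$. This limit is positive for $x\ne1$. So for fixed $\varepsilon>0$ and large $N$, we have $q_n\gtrsim_\varepsilon p_n/p_N+n/N$ whenever $|n-N|\ge\varepsilon N$. Hence
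$$\sum_{n\ge2,\ |n-N|\ge\varepsilon N}\Big(\frac{p_n}{p_N}+\frac nN\Big)|z_n|^2=o(\eta^2).\tag{3.9}$$

*The quantity $P$ rotates.* In the identity
$$S-\frac{p_N}NP=p_N\sum_{n\ge2}\Big(\frac{p_n}{p_N}-\frac{n+1}N\Big)z_{n+1}\bar z_n,$$
the terms with $|n-N|\le2\varepsilon N$ contribute $O(\varepsilon Y_*)$. The others contribute $o(Y_*)$ by (3.9). Since $\varepsilon$ is arbitrary, the difference is $o(Y_*)$.

Now (3.7) and Lemma 3.2 give $\dot P=i\frac{p_N}NP+o(Y_*)$. By the choice of $T_0$ and (3.2),
$$P(T_0)=-P(0)+o(\kappa).$$
We have $\|\nabla r\|^2=2E+M+2\operatorname{Re}P$. At time $0$ this is $O(\eta^2)=o(\kappa)$, so $\operatorname{Re}P(0)=-\kappa+o(\kappa)$. Consequently
$$\|\nabla r(T_0)\|^2=(4+o(1))\kappa.\tag{3.10}$$

*Return to the original frame.* Since $\int_0^{T_0}|\beta|\lesssim\kappa$, the group element $V=V(T_0)$ is within $O(\kappa)$ of the identity. In particular, $V\Delta V^{-1}-\Delta$ is a combination of $J_0,J_\pm$ with coefficients $O(\kappa)$. Define
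$$f=\eta^{-1}V^{-1}\sum_{2\le n\le2N}z_n(T_0)\ell_n.$$
By (3.9) and (3.10),
$$w(T_0)=aV^{-1}\ell_0+\eta f+o_{L^2}(\eta),$$
$$\|f\|=1+o(1),\qquad\|\nabla f\|^2=(4+o(1))N,\qquad\|f\|_{\Sigma^2}\lesssim N.$$
The inequality $\|\nabla f\|^2\le N\|f\|^2+\|1_{|\xi|\ge\sqrt N}\hat f\|\,\|\Delta f\|$ then shows that $\|1_{|\xi|\ge\sqrt N}\hat f\|\gtrsim1$.

Let $0\le\zeta\le1$ be smooth, with $\zeta=0$ on $\{|\xi|\le1/2\}$ and $\zeta=1$ on $\{|\xi|\ge1\}$. Put $\varphi_0=\zeta(D/\sqrt N)f$. Then
$$(f,\varphi_0)\gtrsim1,\qquad\|\varphi_0\|_{H^{-s}}\lesssim N^{-s/2},\qquad\|\langle y\rangle\varphi_0\|\lesssim\sqrt N.$$
Also $|(V^{-1}\ell_0,\varphi_0)|\lesssim\|\varphi_0\|_{H^{-2}}\lesssim N^{-1}=o(\eta)$. So for a small constant $c>0$, the function $\varphi=cN^{s/2}\varphi_0$ satisfies
$$\|\varphi\|_{H^{-s}}\le1,\qquad |(w(T_0),\varphi)|\gtrsim\eta N^{s/2}=N^{(s-1)/2-\gamma}.$$
On the other hand, $\|w(0)\|_{H^s}+\|w\|_{\Sigma^1}\lesssim1$.

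For $b>0$, the function $b\,w(b^2\tau/4)$ solves (CR). Take $b$ to be a small multiple of $\delta$, and choose $N$ so that $N^{(s-1)/2-\gamma}$ is comparable to a large multiple of $K/\delta$. We obtain an amplifier with $T\lesssim_\delta K^{3/(s-1-2\gamma)}$ and $L\le K^C$. It remains to fix $\gamma$ so small that $3/(s-1-2\gamma)<\theta$. ∎

## 4. Amplifiers in dimension three

**Proposition 4.1.** *Let $d=3$, $0<\delta\le1$ and $\theta>3/(s-1)$. For all large $K$ there is a $(\delta,K,T,L)$-amplifier with $T,L\le\exp(K^{3\theta})$.*

*Proof.* We use functions that vary slowly in the third variable. Write points as $(y,z)\in\mathbb R^2\times\mathbb R$, and let $\mathcal X_j=L^2_yH^j_z$. For $0\le\varepsilon\le1$, define $\mathcal T_\varepsilon$ like $\mathcal T$, with $\Delta$ replaced by $\Delta_y+\varepsilon^2\partial_z^2$.

The two-dimensional Strichartz and dispersive estimates hold for Hilbert-valued functions. For $j\ge1$, the space $H^j_z$ is an algebra on which $e^{it\varepsilon^2\partial_z^2}$ is unitary. So the $L^4_{t,y}$ estimate and its dual show that $\mathcal T_\varepsilon$ is bounded on $\mathcal X_j$, uniformly in $\varepsilon$. Moreover,
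$$\|\mathcal T_\varepsilon(f)-\mathcal T_0(f)\|_{\mathcal X_1}\lesssim\varepsilon^{3/4}\|\langle y\rangle f\|_{\mathcal X_3}^3.\tag{4.1}$$
Indeed, for $|t|\le1/\varepsilon$ the operator $e^{it\varepsilon^2\partial_z^2}-1$ has norm at most $\varepsilon$ from $H^3_z$ to $H^1_z$. On $|t|\ge1/\varepsilon$, dispersion bounds each of the three factors in $L^4_{t,y}H^1_z$ by $C\varepsilon^{1/4}\|f\|_{L^{4/3}_yH^1_z}\lesssim\varepsilon^{1/4}\|\langle y\rangle f\|_{\mathcal X_1}$.

Choose $3/(s-1)<\theta_1<\theta_2<\theta$. Let $(w_2,\varphi_2)$ be a two-dimensional $(c\delta,2K,T_2,L_2)$-amplifier from Proposition 3.1, with $c$ small and $T_2\le K^{\theta_1}$. Take $\chi\in C_c^\infty(\mathbb R;[0,1])$ equal to $1$ on $[0,1]$. Then
$$\tilde v(\tau,y,z)=\chi(z)\,w_2(\chi(z)^2\tau,y)$$
solves $i\partial_\tau\tilde v=\mathcal T_0(\tilde v)$. Each time derivative of $w_2$ is $O(1)$ in $\Sigma^1$, since $\mathcal T$ is bounded on that space. Hence on $[0,T_2]$,
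$$\|\tilde v\|_{\mathcal X_1}\lesssim T_2,\qquad\|\langle y\rangle\tilde v\|_{\mathcal X_3}\lesssim T_2^3.$$

Set $\varepsilon=\exp(-K^{3\theta_2})$ and solve $i\partial_\tau v=\mathcal T_\varepsilon(v)$ in $\mathcal X_1$ with $v(0)=\tilde v(0)$. By (4.1), Gronwall's inequality and continuity, for large $K$ the solution exists on $[0,T_2]$ and
$$\|v-\tilde v\|_{\mathcal X_1}\le C\varepsilon^{3/4}T_2^{10}e^{CT_2^3}\le\frac1{2L_2}.$$

Define
$$w(\tau,y,z)=\varepsilon^{1/2}v(\varepsilon\tau,y,\varepsilon z),\qquad\varphi(y,z)=\varepsilon^{1/2}\varphi_2(y)1_{[0,1]}(\varepsilon z),\qquad T=T_2/\varepsilon.$$
Then $w$ solves (CR) on $\mathbb R^3$, and $\|w(0)\|_{H^s}\le\delta$ if $c$ is small. By the symmetry argument of Section 2.2, $w$ lies in every $H^k$ and conserves its $H^1$ norm. We have $\|\varphi\|_{H^{-s}}\le1$ and $|(w(T),\varphi)|\ge2K-1\ge K$. Both weighted norms in the definition of an amplifier are $O(L_2\varepsilon^{-s})$. ∎

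## 5. Superposition with an unknown solution

Let $\mathbf e$ be the first coordinate vector. For large $\lambda$ define the unitary map
$$Gf(x)=\lambda^{d/2}f\big(\lambda(x-\lambda\mathbf e)\big).$$
For $a\ge0$ it satisfies
$$\lambda^{-a}\|Gf\|_{\Sigma^a}\lesssim\|f\|_{H^a}+\lambda^{-2a}\|\langle y\rangle^af\|.\tag{5.1}$$

**Proposition 5.1.** *Let $u_0$ be a finite combination of Hermite functions. There are $c_0,C_0>0$, depending only on $d,s,u_0$, with the following property. Let $(w,\varphi)$ be a $(\delta,K,T,L)$-amplifier with $K\ge C_0$, and let*
$$\log\lambda=C_0\big(K^2T+\log(L/\delta)\big).$$
*Then the solution of (GP) with $u(0)=u_0+\lambda^{-s}Gw(0)$ satisfies*
$$\|u(0)-u_0\|_{\Sigma^s}\le C_0\delta,\qquad\sup_{0\le t\le2T\lambda^{2s}}\|u(t)\|_{\Sigma^s}\ge c_0K.$$
*For $d=2$ the same holds for the solution of (CR) with this datum.*

The first inequality follows from (5.1). That estimate also bounds the energy of $u$ in terms of $u_0$ alone. Implicit constants in this section may depend on this bound, but not on $\delta,K,T,L,\lambda$.

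### 5.1 Removing the bulk

Let $\Pi$ be the spectral projector of $H$ onto $(c_1\lambda^2,\infty)$, where $c_1>0$ is a small constant. Then
$$\|(1-\Pi)f\|_{L^p(|x|\ge\lambda/2)}\lesssim e^{-c\lambda^2}\|f\|,\qquad p=2,4.\tag{5.2}$$
To prove this, let $g=(1-\Pi)f$ and $k=\lfloor c_1\lambda^2\rfloor$. Multiplication by $|x|^2$ is bounded from $\Sigma^2$ to $L^2$ and raises the top eigenvalue by at most $4$. Hence $\||x|^{2k}g\|\le(Cc_1\lambda^2)^k\|g\|$. For small $c_1$ this gives the case $p=2$. The case $p=4$ follows by interpolation with $\|g\|_{L^\infty}\lesssim\lambda^2\|g\|$.

Under the change of variables in $G$, the region $|x|<\lambda/2$ lies in $|y|>\lambda^2/2$. So the dual of (5.2) gives
$$\|(1-\Pi)Gf\|\lesssim\lambda^{-2s}\|\langle y\rangle^sf\|.\tag{5.3}$$

Define $\mathcal Wf=\lambda^sG^{-1}\Pi f$. Then
$$\|\mathcal Wf\|_{H^s}\lesssim\lambda^s\|\Pi f\|+\|\Pi f\|_{\dot H^s}\lesssim\|f\|_{\Sigma^s}.\tag{5.4}$$

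### 5.2 Test functions that avoid the origin

The angular momentum $\Omega=x_1D_2-x_2D_1$ commutes with $H$, and $G^{-1}\Omega G=\lambda^2D_2+\Omega$. Fix an integer $m\ge6s$. For a Schwartz function $g$ with $\|g\|_{\Sigma^{3m}}\le1$, set
$$\phi=(D_2+\lambda^{-2}\Omega)^mg,\qquad\psi(t)=e^{-itH}G\phi=\lambda^{-2m}\Omega^me^{-itH}Gg.$$
Then $\|\phi\|_{\Sigma^m}\lesssim1$ and $\|\phi-D_2^mg\|\lesssim\lambda^{-2}$. Put
$$\rho(x)=(\lambda/\langle x\rangle)^{3(s-\nu)},\qquad\mathcal R=\{|t|\le1/\lambda,\ |x|\ge\lambda/2\},\qquad \mathcal R^c=(I\times\mathbb R^d)\setminus\mathcal R.$$

**Lemma 5.2.** *We have $\|(1+\rho)\psi\|_{L^4(I\times\mathbb R^d)}\lesssim\lambda^\nu$ and $\|\rho\psi\|_{L^4(\mathcal R^c)}\lesssim\lambda^{\nu-1/8}$.*

*Proof.* By (2.2) and (5.1), $\|\psi\|_{L^4}\lesssim\lambda^\nu$. Pointwise, $|\Omega^mF|\lesssim\langle x\rangle^m\sum_{|\alpha|\le m}|\partial^\alpha F|$. Hence
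$$\|(\lambda/\langle x\rangle)^m\psi\|_{L^4}\lesssim\lambda^{-m}\|Gg\|_{\Sigma^{m+\nu}}\lesssim\lambda^\nu.$$
Since $m\ge6s$, we get $\|(1+\rho^2)\psi\|_{L^4}\lesssim\lambda^\nu$, which proves the first claim. By Cauchy–Schwarz, the second claim follows once we show that $\|\psi\|_{L^4(\mathcal R^c)}\lesssim\lambda^{\nu-1/4}$.

The dispersive estimate gives $\|\psi(t)\|_{L^4}\lesssim(\lambda|t|)^{-d/4}$. So the region $|t|\ge1/\lambda$ contributes $O(\lambda^{-1/4})$.

For $|t|\le1/\lambda$, use $e^{itH}xe^{-itH}=x\cos2t+D\sin2t$ to write
$$(x-\lambda\mathbf e\cos2t)\psi=\lambda^{-1}\cos2t\;e^{-itH}G(y\phi)+\lambda\sin2t\;e^{-itH}G(D\phi).$$
On this time interval the right side is $O(\lambda^\nu)$ in $L^4_{t,x}$. On $|x|<\lambda/2$ the factor on the left has size $\gtrsim\lambda$. So this region contributes $O(\lambda^{\nu-1})$. ∎

### 5.3 One oscillation in the trap

Set $h=\lambda^{d-2-2s}$. Then $\lambda^{-2s}\le h\le\lambda^{-1}$.

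**Lemma 5.3.** *Let $\|f\|_{\Sigma^s}\le A$ and $\|f\|_{\Sigma^1}\lesssim1$. Let $u$ be either $e^{-itH}f$ or the solution of (GP) with datum $f$. Then*
$$\lambda^s\int_I\!\int|u|^3|\psi|\lesssim hA^3,\qquad\Big|\lambda^s\int_I(|u|^2u,\psi)\,dt-h\,(\mathcal T(\mathcal Wf),\phi)\Big|\lesssim hA^3\lambda^{-1/8}.$$

*Proof.* Let $U=e^{-itH}\Pi f=\lambda^{-s}e^{-itH}G\mathcal Wf$. By (2.2), Duhamel's formula and (2.4),
$$\|\langle x\rangle^{s-\nu}u\|_{L^4(I\times\mathbb R^d)}+\|\langle x\rangle^{s-\nu}U\|_{L^4(I\times\mathbb R^d)}\lesssim A.$$
Note that $\lambda^s\lambda^{-3(s-\nu)}\lambda^\nu=h$. Hölder's inequality and Lemma 5.2 therefore give the first claim, and also
$$\lambda^s\iint_{\mathcal R^c}(|u|^3+|U|^3)|\psi|\lesssim hA^3\lambda^{-1/8}.$$

In $L^4(\mathcal R)$, both $u$ and $U$ are $O(A\lambda^{\nu-s})$. Write
$$u-U=(u-e^{-itH}f)+(1-\Pi)e^{-itH}f.$$
Apply (2.2) and (2.4) with $b=1/\lambda$ to the first term, and (5.2) to the second. This gives $\|u-U\|_{L^4(\mathcal R)}\lesssim A\lambda^{\nu-s-1/3}$. Altogether,
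$$\lambda^s\int_I(|u|^2u,\psi)\,dt=\lambda^s\int_{|t|\le1/\lambda}(|U|^2U,\psi)\,dt+O(hA^3\lambda^{-1/8}).$$

Now use (2.1) and the variables $t'=\frac12\lambda^2\tan2t$ and $y=\lambda(x/\cos2t-\lambda\mathbf e)$. With $W=\mathcal Wf$, the main term becomes
$$h\int_{|t'|\le\frac12\lambda^2\tan(2/\lambda)}\Big(1+\frac{4t'^2}{\lambda^4}\Big)^{\frac{d-2}2}\big(|e^{it'\Delta}W|^2e^{it'\Delta}W,\,e^{it'\Delta}\phi\big)\,dt'.$$
The weight is $1+O(\lambda^{-2})$ on the domain of integration. By (2.3) and (5.4), $\|e^{it'\Delta}W\|_{L^4}\lesssim A$. By dispersion, $\|e^{it'\Delta}\phi\|_{L^4(|t'|\ge\lambda)}\lesssim\lambda^{-1/4}$. So the main term equals $h(\mathcal T(W),\phi)+O(hA^3\lambda^{-1/4})$. ∎

The functions $D_2^mg$ do not see the frequencies $\xi_2=0$, which include those of the rays through the origin. The next lemma shows that this causes no loss.

**Lemma 5.4.** *There is $c_2>0$ with the following property. If $\|f\|_{H^1}\le B$ and $|(f,D_2^mg)|\le B\lambda^{-1/8}\|g\|_{\Sigma^{3m}}$ for all Schwartz $g$, then $\|f\|_Z\lesssim B\lambda^{-c_2}$.*

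*Proof.* Let $\|\langle y\rangle^\sigma q\|\le1$ and $b\ge1$. Take $\chi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$, and put
$$q_1=1_{|y|\le b}\,q,\qquad\hat q_2=\chi(|\xi|/b)\big(1-\chi(b^2\xi_2)\big)\hat q_1.$$
Then $\|q-q_1\|\le b^{-\sigma}$.

For each fixed $\xi_2$, Cauchy–Schwarz in $y_2$ bounds the $L^2$ norm of $\hat q_1$ in the other variables by $Cb^{1/2}$. So the $L^2$ norm of $\hat q_1$ on $\{|\xi_2|\le2b^{-2}\}$ is $O(b^{-1/2})$. It follows that $\|q_1-q_2\|_{H^{-1}}\lesssim b^{-1/2}$.

Finally, $q_2=D_2^mg$ with $\hat g=\xi_2^{-m}\hat q_2\in C_c^\infty$, and $\|g\|_{\Sigma^{3m}}\lesssim b^C$. Hence
$$|(f,q)|\lesssim B(b^{-\sigma}+b^C\lambda^{-1/8}).$$
Take $b$ to be a small power of $\lambda$. ∎

### 5.4 Proof of Proposition 5.1

Let $A=c_0K$, where $c_0\le1$ will be fixed below and $C_0\ge1/c_0$. Suppose that $\|u(t)\|_{\Sigma^s}\le A$ on $[0,2T\lambda^{2s}]$. For $0\le n\le n_*=\lfloor T/h\rfloor$, set
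$$t_n=n\pi/2,\qquad v_n=e^{it_nH}u(t_n),\qquad W_n=\mathcal Wv_n,$$
$$\mathcal E_n=W_n-W_0+ih\sum_{j<n}\mathcal T(W_j).$$
All the times $t_n$ lie in the assumed interval. By (5.4), $\|W_n\|_{H^s}\lesssim A$, and so $\|\mathcal E_n\|_{H^1}\lesssim TA^3$.

*The defect $\mathcal E_n$ is small in $Z$.* For $\phi,\psi$ as in Section 5.2, the equation gives
$$(v_n-v_0,G\phi)=-i\int_0^{t_n}(|u|^2u,\psi)\,dt.$$
Decompose this integral as
$$\int_0^{t_n}=\sum_{j<n}\int_{t_j+I}-\int_{-\pi/4}^0+\int_{t_n-\pi/4}^{t_n}.$$
The operator $e^{it_jH}$ is a phase times a power of the reflection. So $e^{it_jH}u(t_j+\cdot)$ is the solution of (GP) with datum $v_j$, and Lemma 5.3 applies on each interval $t_j+I$. Its first estimate handles the two boundary integrals.

By (5.3), $(W_n,\phi)=\lambda^s(v_n,G\phi)+O(A\lambda^{-s})$. Summing over $j$, we get
$$|(\mathcal E_n,\phi)|\lesssim TA^3\lambda^{-1/8}.$$
Replacing $\phi$ by $D_2^mg$ costs $O(TA^3\lambda^{-2})$. Lemma 5.4 then gives
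$$\|\mathcal E_n\|_Z\lesssim TA^3\lambda^{-c_2}.\tag{5.5}$$

*Comparison with the amplifier.* Since $\|w\|_{H^1}\le1$,
$$\Big\|w(nh)-w(0)+ih\sum_{j<n}\mathcal T(w(jh))\Big\|_{H^1}\lesssim hT.$$
For large $\lambda$ we have $\Pi u_0=0$, so (5.3) gives $\|W_0-w(0)\|\lesssim L\lambda^{-2s}$.

Subtract the two discrete equations, and apply Lemma 2.2 and the discrete Gronwall inequality. Since $\|w(T)-w(n_*h)\|\lesssim h$, we obtain, for some $c>0$,
$$\|W_{n_*}-w(T)\|_Z\le C(L+TA^3)\lambda^{-c}e^{CA^2T}.$$
As $A\le K$, the right side is at most $1/L$ when $C_0$ is large. Therefore
$$K\le|(w(T),\varphi)|\le\|W_{n_*}\|_{H^s}+L\|W_{n_*}-w(T)\|_Z\le Cc_0K+1.$$
The constant $C$ does not depend on $c_0$ or $C_0$. Taking $c_0$ small and then $C_0$ large gives a contradiction.

*The case of (CR).* Let $d=2$, and let $u$ solve (CR) with the same datum and the same assumed bound. Put $W(\tau)=\mathcal Wu(\tau/h)$ for $0\le\tau\le T$. By (2.6) and the linear case of Lemma 5.3,
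$$\frac d{d\tau}\lambda^s\big(u(\tau/h),G\phi\big)=-i(\mathcal T(W),\phi)+O(A^3\lambda^{-1/8}).$$
As before, (5.3), (5.4) and Lemma 5.4 show that $W(\tau)-W(0)+i\int_0^\tau\mathcal T(W)$ satisfies (5.5). Lemma 2.2 and the integral form of Gronwall's inequality give the same bound on $\|W(T)-w(T)\|_Z$, and hence the same contradiction. ∎

## 6. Proofs of the theorems

**Theorems 1 and 2(a).** Fix $\alpha>0$ in the stated range. Let
$$\Gamma(t)=(\log(3+t))^\alpha\quad(d=2),\qquad\Gamma(t)=(\log\log(30+t))^\alpha\quad(d=3).$$
The restriction on $\alpha$ allows us to choose $\theta>3/(s-1)$ with $\alpha(2+\theta)<1$ if $d=2$, and with $3\alpha\theta<1$ if $d=3$. For $k\in\mathbb N$ define
$$\mathcal F_k=\{u(0)\in\Sigma^s:\ \|u(t)\|_{\Sigma^s}\le k\,\Gamma(t)\text{ for all }t\ge0\}.$$
This set is closed. Indeed, the flow is continuous from $\Sigma^s$ to $L^2$ at each time, and the $\Sigma^s$ norm is lower semicontinuous on $L^2$.

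Suppose that $\mathcal F_k$ has nonempty interior. The interior contains a finite combination $u_0$ of Hermite functions. With $C_0$ from Proposition 5.1, fix $\delta$ so that $\mathcal F_k$ contains the closed ball of radius $C_0\delta$ about $u_0$.

Apply Proposition 5.1 to the amplifiers of Proposition 3.1 or 4.1, and let $K\to\infty$. The time $t_*=2T\lambda^{2s}$ satisfies
$$\log t_*\lesssim K^{2+\theta}\quad(d=2),\qquad\log\log t_*\lesssim K^{3\theta}\quad(d=3).$$
Thus $c_0K\le k\,\Gamma(t_*)=o(K)$, a contradiction.

By Baire's theorem, the complement of $\bigcup_k\mathcal F_k$ is a dense $G_\delta$ set. The norm is locally bounded in time, so on this set
$$\limsup_{t\to\infty}\|u(t)\|_{\Sigma^s}/\Gamma(t)=\infty.$$
Intersect these sets over rational $\alpha$. For (CR), this proves Theorem 2(a).

For (GP), inequality (2.5) lets us replace the $\Sigma^s$ norm by the $H^s$ norm. The symmetry $u(t)\mapsto\overline{u(-t)}$ gives a dense $G_\delta$ set for negative times. Intersecting the two sets proves Theorem 1. ∎

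**Theorem 2(b).** Fix $0<\alpha<(s-1)/3$, and choose $\theta>3/(s-1)$ with $\alpha\theta<1$. As above, it suffices to show that the closed set of data in $H^s$ whose solutions have $H^s$ norm at most $k(1+\tau)^\alpha$ for all $\tau\ge0$ has empty interior.

Suppose that it contains the closed ball of radius $\delta\le1$ about $f$. Let $(w,\varphi)$ be an amplifier from Proposition 3.1, and let $w_R$ solve (CR) with datum $f(\cdot+R\mathbf e)+w(0)$. This is a translate of a solution starting in the ball, so
$$\|w_R(T)\|_{H^s}\le k(1+T)^\alpha.$$
The $H^1$ norms of the $w_R$ are bounded uniformly in $R$ and $\tau$, and $\|f(\cdot+R\mathbf e)\|_Z\to0$ as $R\to\infty$. Lemma 2.2 and Gronwall's inequality give $w_R(T)\to w(T)$ in $Z$. Testing against $\varphi$ yields $K\le k(1+K^\theta)^\alpha$, which is false for large $K$. ∎
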